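\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb C}
\newcommand{\Kk}{\mathbb K}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Mm}{\mathfrak M}
\newcommand{\YM}{\mathrm{YM}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}

\newtheorem{teor}{Theorem}[section]
\newtheorem{coro}[teor]{Corollary}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}

\title[Rank stable Yang--Mills sublevel sets]{Rank stable sublevel sets of the Yang--Mills functional over the four sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setlength{\parindent}{0em}
\setlength{\parskip}{1.5ex}

\begin{abstract}
We determine the weak homotopy type of every open sublevel set of the Yang--Mills functional on based connections over $S^4$, in the rank stable limit, for all three series of classical groups. Each one is a Schubert variety. For unitary groups of large finite rank this gives the exact min-max energy of every homotopy class of families of connections of a given dimension.
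\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Morse theory of the Yang--Mills functional over the round sphere $S^4$ when the rank of the gauge group tends to infinity. Let $\Bb_k^r$ be the space of $U(r)$ connections of charge $k$ modulo based gauge transformations. We normalize the energy as
\[
\YM(A)=\frac1{8\pi^2}\int_{S^4}|F_A|^2 .
\]
Then $\YM\geq|k|$, with equality on the moduli space $\Mm_k^r$ of based instantons. Kirwan \cite{Kir94} and Sanders \cite{San95} showed that
\begin{equation}\label{eqKS}
\Mm_k^\infty\simeq BU(|k|).
\end{equation}
The other classical groups and the projective plane are treated in \cite{San95}, \cite{NoSa96}, \cite{BrSa00}, and connected sums of projective planes by Santos in \cite{Sa03}, \cite{Sa13}. These computations use monads or holomorphic bundles, so they concern only the minimum of $\YM$.

Behind them is a question going back to Atiyah and Jones \cite{AtJo78}: how is the topology of the whole space $\Bb_k^r$ distributed among the energy levels? Over a Riemann surface the corresponding problem was solved by Atiyah and Bott \cite{AtBo83}. Over $S^4$ the minimum accounts for the topology in low degrees (see \cite{Tau89}, \cite{BHMM93}, \cite{Kir94}). Above the minimum the Palais--Smale condition fails \cite{Tau88}, and there are many non-minimal critical points \cite{SSU89}, \cite{SaSe92}, which have not been classified.

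The closest earlier result on sublevel sets is due to Dayaprema and Waldron \cite{DaWa25}. Building on the gap theorem of \cite{GKS18}, they proved that for $SU(r)$ the set $\{\YM<|k|+2\}$ deformation retracts onto the instantons. At the level $|k|+2$ an instanton--anti-instanton pair can appear; the Yang--Mills equation near that level is studied in \cite{WaYi26}. Here we describe the rank stable sublevel sets at all energies.

\subsection{Results}

Reversing the orientation if necessary, we assume $k\geq0$. Let $\Bb_k$ be the direct limit of the spaces $\Bb_k^r$ under addition of trivial connections, and put
\[
\Bb_k^{<c}=\{A\in\Bb_k:\YM(A)<c\}.
\]

Let $G_n$ be the Grassmannian of $(n+k)$-planes $V\subset\Cc^n\oplus\Cc^{n+k}$. We embed $G_n$ in $G_{n+1}$ by adding a basis vector to each summand and adjoining the first of these two vectors to $V$. The direct limit is $BU$. Let $X_{k,l}\subset BU$ be the limit of the Schubert varieties
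\[
\{V\in G_n:\dim(V\cap\Cc^n)\geq n-l\}.
\]
The space $BU$ has one cell of dimension $2|\mu|$ for each partition $\mu=(\mu_1\geq\mu_2\geq\cdots)$, and $X_{k,l}$ is the subcomplex given by $\mu_{k+l+1}\leq l$. In particular $X_{k,0}=BU(k)$.

Let $S^\pm$ be the spinor bundles of $S^4$ and let $\theta$ be Clifford multiplication, regarded as a 1-form. For $V\in G_n$ let $T:V\to\Cc^n$ be the orthogonal projection. The $Spin(5)$-invariant connections
\begin{equation}\label{eqbeta}
\nabla+\tfrac12\,\theta\otimes(T+T^*)\quad\text{on}\quad(S^+\otimes V)\oplus(S^-\otimes\Cc^n)
\end{equation}
define a map $\beta:BU\to\Bb_k$ (the framing is specified in section \ref{secbeta}). We write $D_A^\pm$ for the Dirac operators coupled to $A$.

\begin{teor}\label{main}
Let $k,l\geq0$ and $k+2l<c\leq k+2l+2$. Then there are weak homotopy equivalences
\[
X_{k,l}\overset{\beta}{\longrightarrow}\Bb_k^{<c}\hookrightarrow\{A\in\Bb_k:\dim\Ker D_A^-\leq l\}.
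\]
\end{teor}

The case $l=0$ also follows from \eqref{eqKS} and \cite{DaWa25}. The second equivalence says that zero modes of the Dirac operator are the only obstruction to lowering the energy of a family of connections.

\begin{coro}\label{corohom}
For $c$ as above, the integral homology of $\Bb_k^{<c}$ is free, lies in even degrees, and injects onto a direct summand of $H_*(\Bb_k)$. With $(q)_j=(1-q)\cdots(1-q^j)$,
\[
\sum_i\operatorname{rank}H_{2i}(\Bb_k^{<c})\,q^i=\sum_{j=0}^l\frac{q^{j(k+j)}}{(q)_{k+j}\,(q)_j}.
\]
The connectivity of the inclusion $\Bb_k^{<c}\to\Bb_k$ is exactly $2(l+1)(k+l+1)-1$.
\end{coro}

So the sublevel sets behave as those of a perfect Morse--Bott function whose $j$th critical manifold has index $2j(k+j)$ and consists of the direct sums of a $(k+j)$-instanton and a $j$-anti-instanton. We do not classify the actual critical points. The theorem shows that in the limit they produce no further topology.

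Theorem \ref{main} is a statement about the limit $r\to\infty$, but it has the following consequence in finite rank.

\begin{coro}\label{corominmax}
Let $P$ be a finite complex of dimension $d\geq1$, let $r\geq3d+2k$, and let $h$ be a homotopy class of maps $P\to\Bb_k^r$. Let $l$ be the least integer such that the induced map $P\to\Bb_k\simeq BU$ can be deformed into $X_{k,l}$. Then
\[
\inf_{A\in h}\ \max_{z\in P}\YM(A_z)=k+2l,
\]
and the infimum is attained by a family of $Spin(5)$-invariant connections. Moreover $k+2l\leq\sqrt{k^2+2d}$, with equality for the family $\beta|_{G_l}$.
\end{coro}

The same statements hold for $SU(r)$. Indeed, the determinant line of a bundle over $S^4$ is trivial, and scaling the trace part of the connection to zero retracts each $U(r)$ sublevel set onto the $SU(r)$ one.

For the other classical groups we measure charge and energy in the standard complex representation. Let $X_{k,l}(\Kk)$ be defined like $X_{k,l}$, with $\Kk$ in place of $\Cc$.

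\begin{teor}\label{mainreal}
Put $(\Kk,\nu)=(\mathbb R,1)$ for the symplectic groups and $(\Kk,\nu)=(\mathbb H,2)$ for the orthogonal groups. If $k+2l<c\leq k+2l+2$, then the rank stable space of based connections of charge $\nu k$ and energy less than $\nu c$ is weakly equivalent to $X_{k,l}(\Kk)$.
\end{teor}

The proof uses no gradient flow and no analysis of bubbling. We stratify $\Bb_k$ by the number of zero modes, following \cite{Kos70} and \cite{AtJo78}, and show that an energy bound either removes a stratum altogether or does not change its weak homotopy type.

Section 2 fixes the notation. In section 3 we construct a transformation which removes zero modes of one chirality and leaves the curvature of the other chirality unchanged. Section 4 deals with the transversality of the strata. Section 5 contains the central step: the connections without zero modes and with energy below any given bound form a weakly contractible space. Theorem \ref{main} and its corollaries are proved in section 6, and theorem \ref{mainreal} in section 7.

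\section{Connections and spinors}

Here we collect the conventions and standard facts used below. A general reference is \cite{DoKr90}.

\subsection{Families}

Fix a base point $\infty$ on the unit sphere $S^4$ and an integer $s\geq5$. Connections are of class $L^2_s$ and gauge transformations of class $L^2_{s+1}$. Then $\Bb_k^r$ is a Hilbert manifold, weakly equivalent to a component of $\Omega^4BU(r)$, and the space of connections is a principal bundle over it. The maps $\Bb_k^r\to\Bb_k^{r+1}$ are closed embeddings, so a compact subset of $\Bb_k$ lies in some $\Bb_k^r$.

Linear maps carry the Hilbert--Schmidt norm. We put
\[
Y^\pm(A)=\frac1{8\pi^2}\int|F_A^\pm|^2,\qquad k=Y^+-Y^-,\qquad\YM=k+2Y^-.
\]
A \emph{family} over a compact polyhedron $P$ is a Hermitian bundle over $P\times S^4$ with a connection $A_z$ on each slice, depending continuously on $z\in P$. Maps $P\to\Bb_k^r$ correspond to families framed along $P\times\{\infty\}$. Two families are \emph{stably homotopic} if, after adding trivial connections on trivial bundles, they are the ends of a family over $P\times[0,1]$. The next lemma allows us to construct homotopies without keeping track of framings.

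\begin{lema}\label{framing}
Let $\mathcal X\subset\Bb_k$ be invariant under changes of framing. If two maps $P\to\mathcal X$ define families which are stably homotopic through connections in $\mathcal X$, then the maps are homotopic in $\mathcal X$.
\end{lema}
\begin{proof}
A framing extends along a homotopy. So we need only compare two framings of one family $A$. They differ by a map $g:P\to U(r)$. The maps $g\oplus1$ and $1\oplus g$ to $U(2r)$ are homotopic. Changing the framing of $A\oplus\Cc^r$ by $1\oplus g$ does not change the corresponding map to $\Bb_k^{2r}$.
\end{proof}

\subsection{The Dirac operator}

Let $e_1,\dots,e_4$ be a local orthonormal frame. A tangent vector $v$ acts on $S=S^+\oplus S^-$ with $v^*=-v$ and $v^2=-|v|^2$. This action identifies the complexified tangent space with $\Hom(S^+,S^-)$ and with $\Hom(S^-,S^+)$. We have
\begin{equation}\label{eqcliff}
\sum_ie_ive_i=2v,\qquad\sum_ie_ime_i=-2\tr m\ \text{ on }S^-\quad(m\in\End S^+).
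\end{equation}
A 2-form $\omega$ acts by $\hat\omega=\sum_{i<j}\omega_{ij}e_ie_j$, and $\Lambda^\mp$ annihilates $S^\pm$. The form $\theta=\sum e_i\,e^i$ is parallel and $\langle\theta\wedge\theta,\omega\rangle=2\hat\omega$. Thus $\theta\wedge\theta$ is self-dual on $S^+$ and anti-self-dual on $S^-$.

Let $\omega\in\Lambda^-$. Let $\alpha$ be a 1-form whose values are maps out of $S^+$, and $\alpha'$ a 1-form whose values are maps into $S^+$. From $[\hat\omega,e_i]=2\sum_j\omega_{ij}e_j$ we get
\begin{equation}\label{eqpair}
\langle\alpha\wedge\theta,\omega\rangle=-\tfrac12\sum_i\alpha_ie_i\,\hat\omega,\qquad
\langle\theta\wedge\alpha',\omega\rangle=-\tfrac12\,\hat\omega\sum_ie_i\alpha'_i .
\end{equation}

Since $S^\pm$ is isomorphic to its dual, we may regard a spinor with values in $E$ as a bundle map $\Phi:S^\pm\to E$. Then
\[
D_A^\pm\Phi=\sum_i(\nabla_i\Phi)\,e_i .
\]
The two operators are adjoint to each other. Put $n_\pm(A)=\dim\Ker D_A^\pm$. These functions are upper semicontinuous, and the index theorem gives $n_+-n_-=k$.

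The curvature of $S$ is $F_S=-\frac14\theta\wedge\theta$, so $\nabla+\frac12\theta$ is flat. The bundle $S^+$ is the standard instanton: it has $F^-=0$, $k=1$ and $n_-=0$, and its only zero modes are the multiples of the identity map. The mirror statements hold for $S^-$. We write $pS^\pm$ for the sum of $p$ copies.

\section{Removing zero modes}

This section is devoted to the following construction.

\begin{teor}\label{transform}
Let $A$ be a connection on $E$ and let $\Psi_1,\dots,\Psi_p\in\Ker D_A^+$ be linearly independent. There is a unitary connection $A'$ on $E\oplus pS^-$, depending continuously and gauge equivariantly on these data, such that
\begin{enumerate}
\item $F_{A'}^-=F_A^-\oplus0$;
\item $\Ker D_{A'}^+\cong\Ker D_A^+/\langle\Psi_1,\dots,\Psi_p\rangle$ and $n_-(A')=n_-(A)$.
\end{enumerate}
\end{teor}

We call $A'$ the \emph{transform} of $A$ along the $\Psi_i$. Reversing the orientation gives a mirror transform along negative zero modes.

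To define $A'$, assemble the $\Psi_i$ into a map $\Psi:S^+\otimes\Cc^p\to E$. Let $\rho=\tr_{S^+}(\Psi^*\Psi)$, a function with values in the Hermitian $p\times p$ matrices. With $\Delta=d^*d$, define $f$ by
\begin{equation}\label{eqf}
(\Delta+2)f=4\rho .
\end{equation}
For $0\neq\zeta\in\Cc^p$ the function $\langle\rho\zeta,\zeta\rangle$ is nonnegative and not identically zero. So $f$ is everywhere positive definite, by the maximum principle. Give $S^-\otimes\Cc^p$ the metric $\langle f\cdot,\cdot\rangle$ and put
\begin{equation}\label{eqtransform}
u=\sum_je_j\otimes f^{-1}\partial_jf,\qquad
\nabla^{A'}=\begin{bmatrix}\nabla^A&\Psi\theta\\ f^{-1}\theta\Psi^*&\nabla-\frac12\theta u\end{bmatrix}.
\end{equation}
Here $*$ refers to the standard metric on $\Cc^p$. For the new metric the off-diagonal entries are negative adjoints of each other, and $\gamma=-\frac12\theta u$ satisfies $f\gamma+\gamma^*f=df$. Hence $A'$ is unitary. We use $f^{1/2}$ to identify its bundle with the Hermitian bundle $E\oplus pS^-$.

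When $A$ is an instanton, \eqref{eqf} is the known relation between the zero modes and the matrix $f$ of the ADHM construction (see \cite{CoGo84}), which suggested this definition. The lower right entry in \eqref{eqtransform} is a matrix version of the 't~Hooft ansatz. We impose no field equation on $A$.

\begin{proof}[Proof of theorem \ref{transform}]
(1) The upper row of the curvature has entries
\[
F_A+\Psi f^{-1}(\theta\wedge\theta)\Psi^*,\qquad\nabla\Psi\wedge\theta-\tfrac12\Psi(\theta\wedge\theta)u .
\]
In both, $\theta\wedge\theta$ acts on $S^+$ and is therefore self-dual. The form $\nabla\Psi\wedge\theta$ is self-dual by \eqref{eqpair} and the Dirac equation. The lower left entry is then self-dual by unitarity. The lower right entry is
\[
F_S+\tfrac12\theta\wedge\nabla u+\tfrac14\theta u\wedge\theta u+f^{-1}\theta\Psi^*\wedge\Psi\theta .
\]
Note that $\sum_je_j\nabla_ju=f^{-1}\Delta f-u^2$. By \eqref{eqcliff} and \eqref{eqpair}, the pairings of these four terms with $\omega\in\Lambda^-$ are
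\[
-\tfrac12\hat\omega,\qquad-\tfrac14\hat\omega(f^{-1}\Delta f-u^2),\qquad-\tfrac14\hat\omega u^2,\qquad\hat\omega f^{-1}\rho .
\]
Their sum vanishes by \eqref{eqf}.

(2) Write a map $S^+\to E\oplus(S^-\otimes\Cc^p)$ as $(\Phi,\sum_je_j\otimes\xi_j)$, where $\xi$ is a $\Cc^p$-valued 1-form. By \eqref{eqcliff}, the two components of its Dirac equation are
\begin{gather*}
D_A^+\Phi+2\Psi\sum_je_j\otimes\xi_j=0,\\
-\widehat{d^-\xi}+d^*\xi-2f^{-1}\sum_j(\partial_jf)\xi_j-2f^{-1}\tr_{S^+}(\Psi^*\Phi)=0 .
\end{gather*}
The second equation takes values in $\End(S^-)\otimes\Cc^p$, and its trace-free part is $d^-\xi=0$. On $S^4$ this means that $\xi=dg$ for some $g:S^4\to\Cc^p$. The first equation then says that $\Phi_0=\Phi+2\Psi g$ lies in $\Ker D_A^+$. After multiplication by $f$ and use of \eqref{eqf}, the rest of the second equation becomes
\[
(\Delta+2)(fg)=2\tr_{S^+}(\Psi^*\Phi_0).
\]
This has a unique solution $g$ for each $\Phi_0$. We obtain a linear surjection
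\begin{equation}\label{eqmodes}
\Ker D_A^+\to\Ker D_{A'}^+,\qquad\Phi_0\mapsto(\Phi_0-2\Psi g,\,dg).
\end{equation}
If $\Phi_0$ is in its kernel, then $g$ is constant and $\Phi_0=2\Psi g$. Conversely $\Phi_0=\Psi\zeta$ with $\zeta$ constant gives $g=\zeta/2$. So the kernel is the span of the $\Psi_i$. Since $A'$ has charge $k-p$, the index theorem gives $n_-(A')=n_-(A)$.
\end{proof}

\begin{coro}\label{bound}
$n_\pm(A)\leq Y^\pm(A)$. In particular $\YM(A)\geq k+2n_-(A)$.
\end{coro}
\begin{proof}
Take $p=n_+(A)$. Then $0\leq Y^+(A')=k-p+Y^-(A)=Y^+(A)-p$. The mirror transform gives the other inequality.
\end{proof}

For curvature bounds forced by a single zero mode of an abelian connection, see \cite{FrLo22}, \cite{WaZh26}.

We call $A$ \emph{free} if the evaluation map $\Ker D_A^+\otimes S^+_\infty\to E_\infty$ is injective. Connections with $n_+=0$ are free, $S^+$ is free, and direct sums of free connections are free.

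A transform of a free connection is also free. To see this, let $\Phi_0$ range over a complement of the span of the $\Psi_i$. The $E$-component of \eqref{eqmodes} at $\infty$ is the value of the zero mode $\Phi_0-2\Psi g(\infty)$ of $A$, and this zero mode determines $\Phi_0$.

\begin{prop}\label{split}
Let $A$ be a family with $p$ continuously varying, linearly independent positive zero modes, and let $A'$ be its transform. Then $A$ is stably homotopic to $A'\oplus pS^+$ by a homotopy along which $Y^\pm$ and $n_\pm$ are constant. If $A$ is free, the homotopy consists of free connections.
\end{prop}
\begin{proof}
For $0\leq t\leq\pi/2$, transform $A\oplus pS^+$ along
\[
(\cos t\cdot\Psi,\ \sin t\cdot1):S^+\otimes\Cc^p\to E\oplus(S^+\otimes\Cc^p).
\]
At $t=0$ we get $A'\oplus pS^+$. At $t=\pi/2$ we have $\rho=2$, $f=4$ and $u=0$. The result is then the sum of $A$ and $p$ copies of $(S,\nabla+\frac12\theta)$, which is trivial. The remaining assertions follow from theorem \ref{transform} and the remarks above.
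\end{proof}

\section{A stratification of $\Bb_k$}

Let $\Uu^r\subset\Bb_k^r$ be the set of free connections, and let $Z_j^r\subset\Uu^r$ be the subset where $n_-=j$. Let $\Uu$ and $Z_j$ be their direct limits over $r$. We show here that the $Z_j^r$ are smooth, and that nothing is lost by restricting to $\Uu$.

\begin{teor}\label{strat}$\,$
\begin{enumerate}
\item $\Uu$ is open. For every open $\mathcal O\subset\Bb_k$ the inclusion $\mathcal O\cap\Uu\to\mathcal O$ is a weak equivalence.
\item $Z_j^r$ is a submanifold of $\Uu^r$ of real codimension $2j(k+j)$, with normal bundle $\Hom(\Ker D^+,\Ker D^-)$.
\item Let $P$ be a compact manifold, possibly with boundary, with $\dim P\leq k$. Any map $P\to\Bb_k$ can be moved into $Z_0$ by an arbitrarily small homotopy in some fixed $\Bb_k^r$.
\end{enumerate}
\end{teor}

For a 1-form $a$ whose values are maps out of $E$, write $a\cdot\Phi=\sum_ia_i\Phi e_i$. The proof rests on two lemmas.

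\begin{lema}\label{onto}
If $A$ is free, then the map
\[
\Omega^1(\mathfrak u(E))\to\Hom(\Ker D_A^+,\Ker D_A^-)
\]
which sends $a$ to the orthogonal projection of $\Phi\mapsto a\cdot\Phi$ is onto.
\end{lema}
\begin{proof}
Let $\Phi_1,\dots,\Phi_p$ be a basis of $\Ker D_A^+$. An element orthogonal to the image is given by $\Xi_1,\dots,\Xi_p\in\Ker D_A^-$ such that
\[
\operatorname{Re}\int\sum_{i,\mu}\tr(a_i\Phi_\mu e_i\Xi_\mu^*)=0
\]
for all skew-Hermitian $a$. Then each $\sum_\mu\Phi_\mu e_i\Xi_\mu^*$ is Hermitian, that is,
\begin{equation}\label{eqherm}
\sum_\mu\left(\Phi_\mu v\,\Xi_\mu^*+\Xi_\mu v\,\Phi_\mu^*\right)=0
\end{equation}
for all tangent vectors $v$.

Since $A$ is free, at any point $x$ near $\infty$ there are maps $\Gamma_\mu:S_x^+\to E_x$ with $\Phi_\kappa^*\Gamma_\mu=\delta_{\kappa\mu}$. Multiply \eqref{eqherm} by $\Gamma_\kappa^*$ on the left and by $\Gamma_\mu$ on the right. We get $vy'+yv=0$ on $S_x^+$, where $y'=\Xi_\kappa^*\Gamma_\mu$ and $y=\Gamma_\kappa^*\Xi_\mu$ are regarded as complex tangent vectors. Taking the trace gives $y'=-y$. Now set $v=e_i$, multiply on the right by $e_i$ and sum. By \eqref{eqcliff} this gives $-6y=0$.

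Hence $\Xi_\kappa^*\Gamma_\mu=0$ for all $\kappa,\mu$. Multiplying \eqref{eqherm} on the right by $\Gamma_\mu$ now gives $\Xi_\mu(x)=0$. So each $\Xi_\mu$ vanishes near $\infty$, and hence everywhere by unique continuation for the Dirac operator.
\end{proof}

\begin{lema}\label{perturb}
Let $A$ be a family over $P$. There are an integer $m$ and a continuous family of 1-forms $b_z$ with values in $\Hom(E,\Cc^m)$ such that
\[
A_{z,t}=\begin{bmatrix}\nabla^{A_z}&-tb_z^*\\tb_z&d\end{bmatrix}
\]
is free for all $z\in P$ and all sufficiently small $t>0$.
\end{lema}
\begin{proof}
Let $D_0$ be the untwisted Dirac operator, which is invertible. Fix a basis $\sigma_1,\sigma_2$ of $S_\infty^+$ and put
\[
L_b(\Phi_1,\Phi_2)=\sum_{\mu=1}^2\left(D_0^{-1}(b\cdot\Phi_\mu)\right)(\sigma_\mu)\in\Cc^m .
\]
In terms of the Green's kernel of $D_0$,
\[
L_b(\Phi_1,\Phi_2)=\int\sum_{i,\mu}b_i\Phi_\mu(e_i\tau_\mu),
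\]
where $\tau_1,\tau_2$ is a frame of $S^-$ away from $\infty$. It is a frame because, by conformal covariance, the kernel is a nonzero scalar multiple of the Euclidean kernel $x/|x|^4$.

The $e_i$ span $\Hom(S^-,S^+)$. So for every nonzero pair $(\Phi_1,\Phi_2)$ there is a form $b$, with $m=1$, such that $L_b(\Phi_1,\Phi_2)\neq0$. By the elliptic estimates, the set of triples $(z,\Phi_1,\Phi_2)$ with $(\Phi_1,\Phi_2)$ a unit vector in $(\Ker D_{A_z}^+)^2$ is compact. Extending such forms continuously over $P$ and taking finitely many of them, we obtain $b_z$ such that $L_{b_z}$ is injective on $(\Ker D_{A_z}^+)^2$ for every $z$.

A zero mode $(\Phi,\phi)$ of $A_{z,t}$ satisfies
\[
\phi=-tD_0^{-1}(b_z\cdot\Phi),\qquad D_{A_z}^+\Phi=t\,b_z^*\cdot\phi .
\]
Suppose $t>0$ and $A_{z,t}$ is not free. Then there is a unit pair $(\Phi_1,\Phi_2)$ of first components of zero modes with $L_{b_z}(\Phi_1,\Phi_2)=0$. If this happened along a sequence with $t\to0$, a subsequence would converge to a unit pair in some $(\Ker D_{A_z}^+)^2$ annihilated by $L_{b_z}$. This is a contradiction.
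\end{proof}

\begin{proof}[Proof of theorem \ref{strat}]
(1) The same compactness of normalized zero modes shows that the non-free connections form a closed set. Given a map $(D^n,S^{n-1})\to(\mathcal O,\mathcal O\cap\Uu)$, lemma \ref{perturb} with $t$ small deforms it, as a map of pairs, into $\mathcal O\cap\Uu$.

(2) The Fredholm operators of index $k$ with $j$-dimensional cokernel form a submanifold whose normal space is $\Hom(\Ker,\operatorname{Coker})$ (see \cite{Kos70}). By lemma \ref{onto}, the map $A\mapsto D_A^+$ is transverse to it at free connections.

(3) First use lemma \ref{perturb} to move the map into some $\Uu^r$. Then make it transverse to the $Z_j^r$ with $j\geq1$, all of which have codimension greater than $k$.
\end{proof}

\section{Connections without zero modes}

Let $\mathcal I^{<c}\subset\Bb_0^{<c}$ be the set of connections whose Dirac operator is invertible. Our goal here is

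\begin{teor}\label{contractible}
For every $0<c\leq\infty$ the space $\mathcal I^{<c}$ is weakly contractible.
\end{teor}

The idea is to add many instantons, use them to cancel $F^-$, and then remove them again with the transform. While the charge is large, negative zero modes have high codimension and can be avoided.

In this section $C$ denotes positive absolute constants. It is essential that they do not depend on the rank.

\subsection{Adding instantons}

That $F^-$ can be reduced by adding small instantons is an idea of Taubes \cite{Tau89}. We need a version with a pointwise estimate. Since the rank may grow, each instanton can be placed in a summand of its own, and no gluing is required.

\begin{prop}\label{lower}
Let $A$ be a framed family with $Y^-<c$, and let $\epsilon>0$. For some $N$, the family $A\oplus NS^+$ is homotopic, through connections with $Y^-<c$, to a family with $\sup|F^-|<\epsilon$.
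\end{prop}
\begin{proof}
Write $F^-=F_A^-$. Let $\lambda>0$ be small, let $\{y_j\}$ be a maximal $\lambda$-separated subset of $S^4$, and let $d_j$ be the distance to $y_j$. The constants in $O(\cdot)$ may depend on the family, but not on $\lambda$, $j$ or the point of $P\times S^4$.

\emph{Step 1: the instantons.} Let $I_j$ be the pullback of $S^+$ under the conformal map $x\mapsto x/\lambda$, in stereographic coordinates centered at $y_j$. It is joined to $S^+$ by a path of self-dual connections. By conformal covariance of the Dirac operator, it has a zero mode $\Psi_j:S^+\to I_j$ with
\[
\Psi_j^*\Psi_j=w_j\cdot1,\qquad w_j=\left(\cos^2(d_j/2)+\lambda^{-2}\sin^2(d_j/2)\right)^{-3}.
\]
The function $w_j$ is comparable to $(1+d_j/\lambda)^{-6}$. For $R\geq1$, a ball of radius $R\lambda$ contains at least one and at most $CR^4$ of the $y_j$. Summing over dyadic annuli, with $w=\sum_jw_j$, we get
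\begin{equation}\label{eqw}
C^{-1}\leq w\leq C,\qquad\sum_jw_jd_j\leq C\lambda .
\end{equation}

\emph{Step 2: a square root of $F^-$.} At $y_j$ write $F^-=\sum_\mu F_\mu\,\omega_\mu$, where $\omega_1,\omega_2,\omega_3$ is an orthonormal basis of $\Lambda^-$. The $\hat\omega_\mu$ are skew-Hermitian on $S^-$, with eigenvalues $\pm i\sqrt2$ and $\tr(\hat\omega_\kappa\hat\omega_\mu)=-4\delta_{\kappa\mu}$. So the endomorphism
\[
H=\frac18\sum_\mu\left(\hat\omega_\mu^t\otimes F_\mu+\sqrt2\otimes(F_\mu^*F_\mu)^{1/2}\right)
\]
of $M_j=(S^-_{y_j})^*\otimes E_{y_j}$ is Hermitian and nonnegative. Regard $H^{1/2}$ as a map $\chi_j:E_{y_j}\to S^-_{y_j}\otimes M_j$. For $m\in\End S^-_{y_j}$, the product $\chi_j^*m\chi_j$ is the partial trace of $m^tH$ over $(S^-_{y_j})^*$. Hence $2\chi_j^*\hat\omega_\mu\chi_j=-F_\mu$ and $|\chi_j^*\chi_j|\leq C|F^-|$ at $y_j$.

Extend $\chi_j$ to a bundle map $E\to S^-\otimes M_j$ with $\nabla\chi_j(y_j)=0$ and with $C^2$ norm $O(1)$, continuously in $z\in P$. To do this, cut off an affine function in one of finitely many fixed local trivializations, and patch with a partition of unity on $P$. Since $F^-$ is of class $C^1$, we have on all of $S^4$
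\begin{equation}\label{eqchi}
\begin{gathered}
\nabla\chi_j=O(d_j),\qquad\chi_j^*(\theta\wedge\theta)\chi_j=-F^-+O(d_j),\\
|\chi_j^*\chi_j|\leq C|F^-|+O(d_j).
\end{gathered}
\end{equation}

\emph{Step 3: the deformation.} Let $I=\bigoplus_jI_j\otimes M_j$. The family is framed, so each $M_j$ is a trivial bundle over $P$. Thus $I$ is homotopic through self-dual connections to a constant family $NS^+$. Let $a$ be the $\Hom(E,I)$-valued 1-form with components $\Psi_j\theta\chi_j$, and put
\[
A_t=\begin{bmatrix}\nabla^A&-ta^*\\ta&\nabla^I\end{bmatrix}.
\]
We estimate the blocks of $F_{A_t}^-$ using \eqref{eqw} and \eqref{eqchi}. The upper left block is
\[
F^-+t^2\sum_jw_j\chi_j^*(\theta\wedge\theta)\chi_j=(1-t^2w)F^-+O(\lambda).
\]
The lower left block is $t\,d^-a$. Since $\nabla\Psi_j\wedge\theta$ is self-dual,
\[
|d^-a|^2\leq C\sum_jw_j|\nabla\chi_j|^2=O(\lambda).
\]
The lower right block is $-t^2(a\wedge a^*)^-$. With $a_i=a(e_i)$, cyclicity of the trace gives
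\[
\sum_{i,h}|a_ia_h^*|^2=\Bigl|\sum_ia_i^*a_i\Bigr|^2=16\Bigl|\sum_jw_j\chi_j^*\chi_j\Bigr|^2\leq C|F^-|^2+O(\lambda).
\]
Altogether, for $0\leq t\leq1$,
\[
|F_{A_t}^-|^2\leq(1-2t^2w+Ct^4)\,|F^-|^2+O(\lambda).
\]
By \eqref{eqw} there are absolute constants $t_0,\delta\in(0,1)$ such that the factor in parentheses is at most $1$ for $t\leq t_0$, and at most $1-\delta$ for $t=t_0$.

As $P$ is compact, for $\lambda$ small the path $A_t$, $0\leq t\leq t_0$, stays in $\{Y^-<c\}$. If $\max_{P\times S^4}|F^-|^2$ is not already zero, then for $\lambda$ small the path also multiplies this maximum by at most $1-\delta/2$. Finitely many repetitions complete the proof.
\end{proof}

\subsection{Small curvature}

The next lemma is the perturbation argument of \cite{Tau82}. We include the proof in order to check that the constants do not depend on the rank. The norm of $L^p$ is written $\|\cdot\|_p$.

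\begin{lema}\label{small}
There is an absolute constant $\epsilon_0>0$ with the following property. Every family of charge $0$ with $\sup|F^-|\leq\epsilon\leq\epsilon_0$ is homotopic to a flat family through connections with $\|F^-\|_3\leq C\epsilon$.
\end{lema}
\begin{proof}
The Weitzenb\"ock formulas for $\mathfrak u(E)$-valued forms on $S^4$ read
\begin{align*}
2d_A^-d_A^*v&=\nabla^*\nabla v+4v+\{F^-,v\}&&(v\in\Omega^-),\\
(d_Ad_A^*+2d_A^*d_A^-)a&=\nabla^*\nabla a+3a+\{F,a\}&&(a\in\Omega^1).
\end{align*}
The braces denote bilinear expressions with $|\{x,y\}|\leq C|x||y|$. For $\epsilon_0$ small, the first formula shows that $d_A^-d_A^*$ is invertible. Given $\eta\in\Omega^-$, solve $d_A^-d_A^*v=\eta$ and put $a=Q\eta=d_A^*v$. Pairing the first formula with $|v|v$ gives $\|v\|_3\leq C\|\eta\|_3$. Since $d_A^*a=\{F^-,v\}$, we also have $\|d_A^*a\|_3\leq C\|\eta\|_3$.

Pairing the second formula with $|a|a$ gives
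\[
\int\left(|a||\nabla a|^2+3|a|^3\right)\leq C\int(|\eta|+|d_A^*a|)\,|a||\nabla a|+C\|F\|_2\|a\|_6^3 .
\]
The first term on the right is at most $\frac12\int|a||\nabla a|^2+C\|\eta\|_3^2\|a\|_6$. Since the charge is zero, $\|F\|_2\leq C\epsilon$. The left side is at least $C^{-1}\|a\|_6^3$, by the Kato and Sobolev inequalities applied to $|a|^{3/2}$. For $\epsilon_0$ small we conclude that $\|Q\eta\|_6\leq C\|\eta\|_3$.

By the contraction principle, the equation
\[
\eta=-F^--(Q\eta\wedge Q\eta)^-
\]
has a unique small solution in $L^3$, and $\|\eta\|_3\leq C\epsilon$. The solution is continuous and gauge equivariant in $A$. We have $a=Q\eta\in L^3_1\subset L^{12}$, so $\eta\in L^6$ and $a\in L^6_1\subset C^0$. Further elliptic bootstrapping gives $a\in L^2_s$, again continuously in $A$. Finally
\[
F^-_{A+ta}=(1-t)F^-+(t^2-t)(a\wedge a)^-,
\]
which has $L^3$ norm at most $C\epsilon$ for $0\leq t\leq1$. The connection $A+a$ is self-dual of charge $0$, hence flat.
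\end{proof}

\subsection{The contraction}

\begin{proof}[Proof of theorem \ref{contractible}]
Let $A:S^n\to\mathcal I^{<c}$, with $n\geq0$. Then $Y^-(A)<c/2$. Choose $\epsilon\leq\epsilon_0$ so small that the homotopy in lemma \ref{small} satisfies $Y^-<\min(c/2,1)$. By corollary \ref{bound}, such a homotopy lies in $\mathcal I^{<c}$.

Proposition \ref{lower} gives a homotopy $B_t$ in $\{Y^-<c/2\}\subset\Bb_N$ with $B_0=A\oplus NS^+$ and $\sup|F_{B_1}^-|<\epsilon$. Adding more copies of $S^+$, we may assume $N\geq n+1$.

By theorem \ref{strat}(3), applied to $S^n\times[0,1]$, a small perturbation achieves $n_-=0$ everywhere while preserving both strict inequalities. The open condition $n_-=0$ already holds for $B_0$. So we may insert the track of the perturbation of $B_0$ at the beginning of the homotopy, and assume that $B_0$ is still $A\oplus NS^+$, up to a trivial summand.

The spaces $\Ker D^+_{B_t}$ now form a rank $N$ vector bundle over $S^n\times[0,1]$. At $t=0$ it is trivialized by the standard zero modes of $NS^+$. Extend this trivialization, and let $B_t'$ be the transform of $B_t$ along it.

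By theorem \ref{transform}, $B_t'$ has charge $0$, no zero modes, and the same $|F^-|$ as $B_t$. Hence it lies in $\mathcal I^{<c}$. As in the proof of proposition \ref{split}, $B_0'$ is the sum of $A$ and a trivial connection. Lemma \ref{small} deforms $B_1'$ within $\mathcal I^{<c}$ to a flat family, and a framed flat family is constant. By lemma \ref{framing}, $A$ is null-homotopic.
\end{proof}

\section{The homotopy type of $\Bb_k^{<c}$}

We now prove theorem \ref{main}, by comparing $BU$, $\Bb_k^{<c}$ and $\Bb_k$ one stratum at a time.

\subsection{The strata}

Put $Z_j^{<c}=Z_j\cap\Bb_k^{<c}$. By corollary \ref{bound} it is empty if $c\leq k+2j$.

\begin{teor}\label{strata}
For $k+2j<c\leq\infty$, the bundles $\Ker D^+$ and $\Ker D^-$ induce a weak equivalence
\[
Z_j^{<c}\simeq BU(k+j)\times BU(j).
\]
\end{teor}
\begin{proof}
Let $p=k+j$. To a $p$-plane $V$ and a $j$-plane $W$ in $\Cc^m$ associate
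\[
(S^+\otimes V)\oplus(S^-\otimes W)\oplus(S_\infty^+\otimes V^\perp)\oplus(S_\infty^-\otimes W^\perp),
\]
with the trivial connection on the last two summands. This connection is naturally framed and free. It has energy $k+2j$, and its spaces of zero modes are $V$ and $W$. As $m$ is arbitrary, the classifying map is onto on homotopy groups.

It remains to show that a map $A:S^n\to Z_j^{<c}$, $n\geq0$, with trivial kernel bundles is null-homotopic. Choose a frame of $\Ker D^+$. Proposition \ref{split} deforms $A$ within $Z_j^{<c}$ to $A'\oplus pS^+$, where $n_+(A')=0$. The spaces $\Ker D^-$ form a bundle along this homotopy, so $\Ker D^-_{A'}$ is trivial.

The mirror of proposition \ref{split} deforms $A'$ to $A''\oplus jS^-$, keeping the energy fixed and keeping $n_+=0$, $n_-=j$. After adding $pS^+$ this is again a homotopy in $Z_j^{<c}$. We have reached
\[
A''\oplus jS^-\oplus pS^+,\qquad A'':S^n\to\mathcal I^{<c-k-2j}.
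\]
Contracting $A''$ by theorem \ref{contractible} gives a null-homotopy in $Z_j^{<c}$.
\end{proof}

\subsection{The map $\beta$}\label{secbeta}

Add to \eqref{eqbeta} the trivial connection with fiber $S^+_\infty\otimes V^\perp$. The fiber at $\infty$ becomes $(S^+_\infty\otimes\Cc^{2n+k})\oplus(S^-_\infty\otimes\Cc^n)$, which does not depend on $V$. This gives a smooth map
\[
\beta:G_n\to\Bb_k^{6n+2k}.
\]
Passing from $G_n$ to $G_{n+1}$ adds the trivial connections $(S,\nabla+\frac12\theta)$ and $S^+_\infty$. So, with a compatible ordering of the bases, these maps commute with stabilization.

Let $\Sigma_j\subset BU$ be the set where $\dim\Ker T^*=j$. A superscript $[l]$ on $BU$, $\Uu$ or $\Bb_k$ denotes the open subset where $\dim\Ker T^*\leq l$, respectively $n_-\leq l$.

\begin{prop}\label{model}$\,$
\begin{enumerate}
\item $Y^-(\beta(V))=\tr(1-TT^*)^2$. In particular $\YM\circ\beta\leq k+2l$ on $X_{k,l}$.
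\item $\beta$ takes values in $\Uu$ and is transverse to $Z_j$, with $\beta^{-1}(Z_j)=\Sigma_j$.
\item $\beta:\Sigma_j\to Z_j$ is a weak equivalence.
\item The inclusion $X_{k,l}\to BU^{[l]}$ is a weak equivalence.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The curvature of \eqref{eqbeta} is $F_S\otimes(1-(T+T^*)^2)$, which gives the formula. On $X_{k,l}$ the operator $1-TT^*$ has rank at most $l$, and its eigenvalues lie in $[0,1]$.

(2) By the singular value decomposition of $T$, the connection \eqref{eqbeta} is the sum of $S^+\otimes\Ker T$, $S^-\otimes\Ker T^*$, and connections $(S,\nabla+\frac t2\theta)$ with $0<t\leq1$. The latter have $Y^\pm=(1-t^2)^2<1$, so they have no zero modes by corollary \ref{bound}. Hence $\beta(V)$ is free, and
\[
\Ker D^+=\Ker T,\qquad\Ker D^-=\Ker T^*.
\]
Since $\Ker T^*\subset V^\perp$, a map $L:\Ker T\to\Ker T^*$ defines a tangent vector to $G_n$ at $V$. The corresponding variation of the connection is $\frac12\theta\otimes(L+L^*)$. Its image in the normal space of $Z_j$ is $-2L$. This proves transversality.

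(3) The map $V\mapsto(\Ker T,\Ker T^*)$ makes $\Sigma_j\cap G_n$ a vector bundle over $Gr(k+j,\Cc^{n+k})\times Gr(j,\Cc^n)$, with fiber $\Hom(\operatorname{Im}T,\Cc^{n+k}/\Ker T)$. Now apply theorem \ref{strata} with $c=\infty$.

(4) Let $n>l$, and let $0\leq\vartheta_1\leq\dots\leq\vartheta_n\leq\pi/2$ be the principal angles between $\Cc^n$ and $V$. In $G_n$, the set $BU^{[l]}$ is given by $\vartheta_{n-l}<\pi/2$, and $X_{k,l}$ by $\vartheta_{n-l}=0$. For $0\leq t\leq1$, rotate $V$ in its principal planes so that each angle $\vartheta$ becomes
\[
\frac\pi2\cdot\frac{\max(\vartheta-t\vartheta_{n-l},0)}{\pi/2-t\vartheta_{n-l}} .
\]
This function fixes $0$ and $\pi/2$. So the deformation is obtained by continuous functional calculus from the product of the reflections in $V$ and in $\Cc^n$, whose eigenvalues have the form $e^{\pm2i\vartheta}$. It is therefore continuous in $(V,t)$, and it retracts $BU^{[l]}\cap G_n$ onto $X_{k,l}\cap G_n$.
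\end{proof}

\subsection{Assembling the strata}

We use the following standard principle. Consider pairs $(M,K)$, where $M$ is a separable Hilbert manifold, possibly of finite dimension, and $K$ is a closed submanifold of finite codimension. A morphism $(M,K)\to(M',K')$ is a smooth map transverse to $K'$ under which the preimage of $K'$ is $K$.

\begin{lema}\label{glue}
Let $(M_n,K_n)\to(M_n',K_n')$ be a map between two sequences of such pairs and morphisms. If the maps $K_n\to K_n'$ and $M_n\setminus K_n\to M_n'\setminus K_n'$ induce weak equivalences of homotopy direct limits, then so do the maps $M_n\to M_n'$.
\end{lema}
\begin{proof}
Let $\widehat M$ be obtained from $M$ by replacing $K$ with its bundle $\partial\widehat M$ of normal directions. This construction is functorial for morphisms. A tubular neighborhood shows that $M\setminus K\to\widehat M$ is a homotopy equivalence, and that $M$ is the homotopy pushout of $K\leftarrow\partial\widehat M\to\widehat M$.

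The sphere bundle $\partial\widehat M_n$ is pulled back from $\partial\widehat M_n'$. Hence in the limit we have weak equivalences on all three terms of the pushout.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
The stratum $Z_j$ is closed in $\Uu^{[j]}$, with complement $\Uu^{[j-1]}$. By theorem \ref{strat}(2), the stabilization maps are transverse to the strata. So proposition \ref{model}, lemma \ref{glue} and induction on $j$ show that
\[
\beta:BU^{[l]}\to\Uu^{[l]}
\]
is a weak equivalence. By proposition \ref{model}(4) and theorem \ref{strat}(1), so is $\beta:X_{k,l}\to\Bb_k^{[l]}$.

Since $c\leq k+2l+2$, corollary \ref{bound} gives $\Bb_k^{<c}\subset\Bb_k^{[l]}$. Since $c>k+2l$, theorem \ref{strata} shows that $Z_j^{<c}\to Z_j$ is a weak equivalence for every $j\leq l$. The same induction now shows that $\Uu\cap\Bb_k^{<c}\to\Uu^{[l]}$ is a weak equivalence. By theorem \ref{strat}(1), so is $\Bb_k^{<c}\to\Bb_k^{[l]}$.

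Finally $\beta(X_{k,l})\subset\Bb_k^{<c}$ by proposition \ref{model}(1). In the sequence $X_{k,l}\to\Bb_k^{<c}\to\Bb_k^{[l]}$ the second map and the composite are weak equivalences. Hence so is the first.
\end{proof}

\begin{proof}[Proof of corollary \ref{corohom}]
Letting $l\to\infty$, we see that $\beta:BU\to\Bb_k$ is a weak equivalence. So $(\Bb_k,\Bb_k^{<c})$ is equivalent to the pair $(BU,X_{k,l})$, all of whose cells have even dimension.

The cells of $X_{k,j}\setminus X_{k,j-1}$ correspond to the partitions with $\mu_{k+j}\geq j\geq\mu_{k+j+1}$, where $\mu_0=\infty$. Such a partition consists of a rectangle with $k+j$ rows and $j$ columns, a partition with at most $k+j$ rows to its right, and a partition with at most $j$ columns below it. This gives the series. The lowest cell outside $X_{k,l}$ has dimension $2(l+1)(k+l+1)$, and it is nonzero in relative homology.
\end{proof}

\begin{proof}[Proof of corollary \ref{corominmax}]
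Suppose a representative of $h$ had energy everywhere below $k+2l$. Then $l\geq1$, and theorem \ref{main} with $c=k+2l$ would deform it into $X_{k,l-1}$. This contradicts the choice of $l$.

Conversely, by cellular approximation the stable class of $h$ is represented by a map $P\to X_{k,l}\cap G_n$ with $n=\lfloor d/2\rfloor$. Its image under $\beta$ has energy at most $k+2l$ and rank $6n+2k\leq r$. The map $BU(r)\to BU$ is $(2r+1)$-connected, so $\Bb_k^r\to\Bb_k$ is $(2r-3)$-connected. Since $2r-3>d$, this family represents $h$.

The cells outside $X_{k,l-1}$ have dimension at least $2l(k+l)$. So the minimality of $l$ gives $2l(k+l)\leq d$, that is, $(k+2l)^2\leq k^2+2d$. For $P=G_l$ we have $d=2l(k+l)$, and the fundamental class does not come from $X_{k,l-1}$. Hence equality holds in that case.
\end{proof}

\section{The symplectic and orthogonal groups}

It remains to prove theorem \ref{mainreal}. A symplectic or orthogonal connection is a unitary connection preserving an antilinear isometry $J$ of $E$, with $J^2=-1$ or $J^2=1$ respectively. The bundles $S^\pm$ carry parallel quaternionic structures $J_S$ which commute with Clifford multiplication.

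The map $\Phi\mapsto J\Phi J_S^{-1}$ gives $\Ker D_A^\pm$ a real structure in the symplectic case and a quaternionic structure in the orthogonal case. We call this a $\Kk$-structure. In particular $n_\pm$ is divisible by $\nu$. Conversely, if $V$ has a $\Kk$-structure, then $S^\pm\otimes V$ is a bundle of the same type as $E$.

\begin{proof}[Proof of theorem \ref{mainreal}]
Work in charge $\nu k$, and let $Z_j$ be the set of free connections with $n_-=\nu j$. Choose all frames of kernel bundles compatibly with the $\Kk$-structures, and add copies of $S^\pm$ in groups of $\nu$. We go through the steps of the unitary proof.

\begin{enumerate}
\item The homotopy in lemma \ref{framing} can be made with real rotations. Formulas \eqref{eqf} and \eqref{eqtransform} commute with the antilinear structures. So the transform and the homotopy of proposition \ref{split} preserve the type of the connection. Corollary \ref{bound} gives $\YM\geq\nu(k+2j)$ when $n_-=\nu j$.

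\item The surjection of lemma \ref{onto} commutes with the involutions induced by $J$, so it is onto on their fixed subspaces. Hence $Z_j$ has codimension $j(k+j)\dim_{\mathbb R}\Kk$, which still exceeds $k$ for $j\geq1$. In lemma \ref{perturb}, replace $b$ by $(b,\overline{bJ})$. This map intertwines $J$ with the structure $(x,y)\mapsto(\bar y,J^2\bar x)$ on $\Cc^m\oplus\Cc^m$, and $L_b$ remains injective. So theorem \ref{strat} holds with the new codimensions.

\item In proposition \ref{lower}, the space $M_j$ has a $\Kk$-structure which commutes with $H$. Thus $\chi_j$ intertwines the structures at $y_j$. Averaging its extension over the involution makes it do so everywhere, and \eqref{eqchi} is unaffected. In lemma \ref{small} the solution preserves $J$ by uniqueness. Theorem \ref{contractible} follows as before.

\item The proof of theorem \ref{strata} now shows that, for $c>k+2j$, the space $Z_j^{<\nu c}$ is weakly equivalent to $BO(k+j)\times BO(j)$ in the symplectic case and to $BSp(k+j)\times BSp(j)$ in the orthogonal case. Formula \eqref{eqbeta} and proposition \ref{model} apply to the Grassmannians over $\Kk$, with all energies multiplied by $\nu$.
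\end{enumerate}

Lemma \ref{glue} requires neither orientability of the normal bundles nor simple connectivity. So the proof of theorem \ref{main} applies and gives the result.
\end{proof}

\end{document}
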